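\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Spectral triangles and the KP-II equation]
{Spectral triangles of the periodic heat operator and uniform Sobolev
bounds for the KP-II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The heat operator $L=\sigma\partial_y-\partial_x^2-u(x,y)$ with a
doubly periodic $L^2$ potential has a spectral curve with a small,
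possibly collapsed, handle for each large frequency. Two branch points
of the handle and the point at which a Bloch solution vanishes at the
origin form a triangle. We prove that $u$ lies in a Sobolev space, or
in any subexponentially weighted space, exactly when the sizes of
these triangles lie in the corresponding sequence space. Moreover,
real isospectral sets are compact. It follows that every real solution
of the KP-II equation on the torus with data in $H^s$, $s\ge0$, of any
size, is bounded in $H^s$ uniformly in time and has a relatively
compact orbit.
\end{abstract}

\maketitle

\section{Introduction}

The heat operator
\be\label{heat}
L=\sigma\partial_y-\partial_x^2-u(x,y),\qquad \sigma=1/\sqrt3,
\ee
with a potential on the torus $\mathbb T^2=(\mathbb R/2\pi\Z)^2$, is
the Lax operator of the Kadomtsev--Petviashvili (KP-II) equation
\be\label{KP}
u_t+u_{xxx}+6uu_x+\partial_x^{-1}u_{yy}=0 .
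\ee
As usual, $u$ is taken to have zero mean in $x$. Thus we put
$e_m=e^{i(m_1x+m_2y)}$ and $\Lambda=\{m\in\Z^2: m_1\ne0\}$, and work in
the space $L^2_0$ of functions $u=\sum_{m\in\Lambda}\hat u(m)e_m$ with
$\|u\|^2=\sum|\hat u(m)|^2<\infty$. If $u$ does not depend on $y$, then
(\ref{KP}) is the KdV equation, and the study of (\ref{heat}) reduces
to that of the Hill operator.

For Hill operators with real potentials, smoothness can be read from
the lengths of the spectral gaps. This goes back to Hochstadt
\cite{Ho}; see McKean and Trubowitz \cite{MT} for the class $C^\infty$
and Trubowitz \cite{Tr} for analytic potentials. A rough complex
potential may have all its gaps closed (Gasymov \cite{Ga}), and
Tkachenko \cite{Tk} found that the Dirichlet eigenvalues supply the
missing information. Kappeler and Mityagin \cite{KM} reduced the
eigenvalue problem near $n^2$ to a $2\times2$ system with off-diagonal
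entries $\beta_n^\pm$. Djakov and Mityagin \cite{DM03,DM06} used this
system to characterize weighted Sobolev spaces; see also P\"oschel
\cite{Po}.

Batal \cite{Ba} obtained such a characterization from the Neumann
spectrum. His main estimate says that two periodic or antiperiodic
eigenvalues and the nearby Neumann eigenvalue span a triangle of size
comparable to $|\beta_n^+|+|\beta_n^-|$. He proves it by selecting, in
a two-dimensional invariant subspace, the vector that satisfies the
additional boundary condition. We shall carry this scheme over to the
non-self-adjoint operator (\ref{heat}).

The spectral theory of (\ref{heat}) was developed by Krichever
\cite{Kr} and by Feldman, Kn\"orrer and Trubowitz \cite{FKT}. They
described the spectral curve as a surface whose handles are indexed by
the frequencies $b\in\Lambda$ and have size governed by $\hat u(b)$.
For very regular data, real-analytic data in particular, this theory
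solves (\ref{KP}) and shows that the solution is almost periodic in
time. It assumes from the start that the potential has many
derivatives.

By a different method, Bourgain \cite{Bo} proved the following.
{\em Equation (\ref{KP}) defines a global flow on the real functions in
$L^2_0$. For each $t$ the map $u_0\mapsto u(t)$ is continuous in $L^2$.
The flow preserves $H^s$ for every $s\ge0$, and smooth data give smooth
solutions.} Herr, Schippa and Tzvetkov \cite{HST} have extended the
local theory below $L^2$.

Bourgain's solutions are global because the $L^2$ norm is conserved.
In contrast with KdV, the higher classical conservation laws do not
control Sobolev norms. Already the Hamiltonian
$\int\big(u_x^2-(\partial_x^{-1}u_y)^2-2u^3\big)$ has an indefinite
quadratic part. Iterating the local theory gives bounds that grow with
time; for the equation in the plane, polynomial bounds were proved by
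Isaza, Mej\'{\i}a and Tzvetkov \cite{IMT}. As far as we know, it has
remained open {\em whether every $H^s$ solution of the periodic KP-II
equation stays bounded in $H^s$}. We show that it does, for all $s\ge0$
and without any smallness assumption.

A {\em weight} is an even function $\omega:\Z^2\to[1,\infty)$ with
$\omega(m+m')\le\omega(m)\omega(m')$. It is {\em subexponential} if
$\omega(nm)^{1/n}\to1$ as $n\to\infty$ for every $m$. We set
$$
H(\omega)=\Big\{u\in L^2_0:\ \sum\omega(m)^2|\hat u(m)|^2<\infty\Big\}.
$$
Subexponential weights give, among others, the isotropic and
anisotropic Sobolev spaces and the Gevrey spaces.

\begin{Theorem}\label{T1}
Let $u(t)$ be the solution of (\ref{KP}) with real data $u_0\in L^2_0$.

(a) For every $s\ge0$ and every compact set $\cK\subset L^2_0$ of real
functions there is a constant $C(s,\cK)$ such that
\be\label{bound}
\sup_{t\in\mathbb R}\|u(t)\|_{H^s}\le C(s,\cK)\,\|u_0\|_{H^s}
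\quad\text{for } u_0\in\cK\cap H^s .
\ee

(b) If $\omega$ is subexponential and $u_0\in H(\omega)$, then
$\{u(t):t\in\mathbb R\}$ is a relatively compact subset of $H(\omega)$.
\end{Theorem}

In particular, for any $\alpha>0$ the constant in (\ref{bound}) can be
chosen to depend only on $s$, $\alpha$ and a bound for
$\|u_0\|_{H^\alpha}$. We do not prove almost periodicity.

Theorem \ref{T1} rests on a spectral description of smoothness. For
$k\in\mathbb C$ the operator
$$
L_k=L_k(u)=e^{-kx}Le^{kx}+k^2=\sigma\partial_y-\partial_x^2-2k\partial_x-u
$$
on $L^2(\mathbb T^2)$ has discrete spectrum. The {\em spectral curve}
is the set $\cC(u)=\{(k,\lambda):\lambda\in Sp(L_k)\}$. For $u=0$ it is
the union of the lines
$$
\lambda=p_c(k):=c_1^2-2ikc_1+i\sigma c_2,\qquad c\in\Z^2 .
$$
The line with index $b\in\Lambda$ meets the line $\lambda=p_0(k)=0$ at
$$
k_b=\frac{\sigma b_2}{2b_1}-\frac{ib_1}{2},
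$$
and $|k_b|\to\infty$ as $|b|\to\infty$. Near $k_b$ we use the
coordinate $\zeta=p_b(k)=-2ib_1(k-k_b)$.

We shall see that the following holds for all but finitely many $b$.
For $|\zeta|\le1/32$ the operator $L_k$ has two eigenvalues, possibly
equal, in the disc $|\lambda|<1/15$. The square $d_b(\zeta)$ of their
difference is analytic and has two zeros $\zeta_b^+,\zeta_b^-$. For
exactly one value $\zeta=\nu_b$, one of these eigenvalues has an
eigenfunction that vanishes at $x=y=0$. The three points form the
{\em spectral triangle}, and we define the gap and the deviation by
$$
\gamma_b=\zeta_b^+-\zeta_b^-,\qquad \delta_b=\zeta_b^+-\nu_b .
$$
Note that $|\gamma_b|$ depends only on the set $\cC(u)$.

\begin{Theorem}\label{T2}
Let $u\in L^2_0$ be complex valued and let $\omega$ be subexponential.
Then
$$
u\in H(\omega)\iff
\sum\omega(b)^2\big(|\gamma_b|+|\delta_b|\big)^2<\infty ,
$$
where finitely many $b$ are omitted. Further, $u$ is real-analytic if
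and only if $|\gamma_b|+|\delta_b|$ decays exponentially in $|b|$. For
real $u$ both statements remain true with $\delta_b$ deleted.
\end{Theorem}

Both theorems will be reduced to the two results below. Put
$a_c=a_c(k)=1+|p_c(k)|$ and
\be\label{rho}
\rho_N(m)=\sup_{|k|\ge N,\ c\in\Z^2}\big(a_ca_{c+m}\big)^{-1/8},\qquad
q_N(m)=\rho_N(m)|\hat u(m)|^2 .
\ee
Lemma \ref{symbol} shows that $\|q_N\|_{\ell^1}\to0$ as $N\to\infty$,
uniformly on compact subsets of $L^2_0$. Given $N$, we call
$b\in\Lambda$ {\em high} if $|k_b|\ge N+1$. We have $q_N\le|\hat u|^2$,
with equality at high $b$ (take $k=k_b$ and $c=0$). For a power series
$f$ and $g\in\ell^1(\Z^2)$, we form $f(g)$ with the convolution powers
$g^{*n}$.

\begin{Theorem}\label{T3}
There are absolute constants $\eta_0,C_0>0$ with the following property,
where $E(z)=\sum_{n\ge2}C_0^nz^n$. If $u\in L^2_0$ and
$\|q_N\|_{\ell^1}\le\eta_0$, then for every high $b$ the spectral
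triangle is defined, and there are numbers $\beta_b^\pm$ such that
\be\label{two}
\tfrac12\big(|\beta_b^+|+|\beta_b^-|\big)\le|\gamma_b|+|\delta_b|
\le5\big(|\beta_b^+|+|\beta_b^-|\big),
\ee
\be\label{err}
|\beta_b^\pm-\hat u(\pm b)|^2\le E(q_N)(\pm b).
\ee
If $u$ is real, then also $|\gamma_b|\ge|\beta_b^+|+|\beta_b^-|$.
\end{Theorem}

\begin{Theorem}\label{T4}
If $u,w\in L^2_0$ are real and $\cC(u)=\cC(w)$, then $\|u\|=\|w\|$.
\end{Theorem}

Estimate (\ref{two}) is the counterpart of \cite[Theorem 3]{Ba}. The
use of Cauchy's inequality on the perturbation series, and of a
nonlinear inequality to recover smoothness, follows
\cite{KM,DM03,DM06}. The passage from weak continuity of the spectrum
to compactness is familiar for Hill operators, and Schmidt \cite{Sc}
used weak continuity of Fermi curves for two-dimensional Dirac
operators. The main new points are that (\ref{err}) and Theorem
\ref{T4} hold for arbitrary $L^2$ potentials.

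We now derive Theorem \ref{T2}, using the statements of Section 2. We
may decrease $\eta_0$ whenever necessary. Fix $N$ as in Theorem
\ref{T3} and write $q=q_N$. Let $\Delta_b=|\gamma_b|+|\delta_b|$; for
real $u$ we may equally take $\Delta_b=|\gamma_b|$. For high $b$,
Theorem \ref{T3} gives
\be\label{up}
\Delta_b^2\le100\sum_\pm\big(q+E(q)\big)(\pm b),
\ee
\be\label{low}
q(b)\le8\Delta_b^2+2E(q)(b).
\ee
By (\ref{up}) and Lemma \ref{series}, smoothness of $u$ implies the
stated decay.

For the converse, let $g(b)=8\Delta_b^2$ for high $b$, and let $g=q$
elsewhere. Then $\|g\|_{\ell^1}\le C\eta_0$ by (\ref{up}), and
$q\le T(q)$ by (\ref{low}), where $T(h)=g+2E(h)$. The map $T$ is a
contraction of a small ball in $\ell^1$ containing $q$, and it
preserves order on nonnegative sequences. Its fixed point is $\Psi(g)$,
where $\Psi$ is the power series determined by
$\Psi(z)=z+2E(\Psi(z))$, $\Psi(0)=0$. Hence $q\le T^n(q)\to\Psi(g)$,
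and
\be\label{major}
|\hat u(b)|^2\le\Psi(g)(b)\quad\text{for high } b .
\ee
Only finitely many $b\in\Lambda$ are not high, so Lemma \ref{series}
completes the proof of Theorem \ref{T2}.

Next we derive Theorem \ref{T1}. Let $\widetilde\cK$ be the set of real
$w\in L^2_0$ that have the same spectral curve as some element of
$\cK$. This set is compact. Indeed, let $\cC(w_n)=\cC(v_n)$ with
$w_n\in\widetilde\cK$ and $v_n\in\cK$. By Theorem \ref{T4},
$\|w_n\|=\|v_n\|$. Along a subsequence, $v_n\to v\in\cK$ in norm and
$w_n\to w$ weakly. Lemma \ref{weak} gives $\cC(w)=\cC(v)$. Then
$\|w\|=\|v\|=\lim\|w_n\|$ by Theorem \ref{T4}, so $w_n\to w$ in norm.

Consequently one $N$ serves for all potentials in $\widetilde\cK$. By
Proposition \ref{cons}, $u(t)\in\widetilde\cK$ for all $t$, and the
numbers $\Delta_b=|\gamma_b|$, with $b$ high, do not depend on $t$. Let
$g_t$ be the sequence $g$ built from $u(t)$. It is independent of $t$
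except at finitely many points, where it is at most
$\|u(t)\|^2=\|u_0\|^2$.

Take $\omega(m)=(1+|m|)^s$. Applying (\ref{up}) to $u_0$ and using
Lemma \ref{series}(b), we get
$\sum\omega^2g_t\le C(s,N)\|u_0\|_{H^s}^2$. Applying (\ref{major}) to
$u(t)$ and using the same lemma, we get (\ref{bound}).

For (b), take $\cK=\{u_0\}$. By Theorem \ref{T2}, the sequences $g_t$
form a relatively compact set in the space $\ell^1(\omega^2)$ with norm
$\sum\omega^2|g|$. By Lemma \ref{series}(a), so do the sequences
$\Psi(g_t)$. Now (\ref{major}) shows that the tails of
$\sum\omega(b)^2|\widehat{u(t)}(b)|^2$ are small uniformly in $t$.
This proves Theorem \ref{T1}.

\section{Preliminary Results}

Throughout, $C$ denotes a positive constant which may change from line
to line. We begin with the free eigenvalues, for which
\be\label{reim}
\re p_c=c_1(c_1+2\im k),\qquad \im p_c=\sigma c_2-2c_1\re k .
\ee

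\begin{Lemma}\label{symbol}
(a) For each $k$ there is at most one $c\ne0$ with $|p_c(k)|\le1/4$,
and such a $c$ belongs to $\Lambda$.

(b) $A:=\sup_k\sum_ca_c(k)^{-7/4}$ is finite.

(c) $\rho_N(m)\to0$ as $N\to\infty$ for each $m\in\Lambda$. Hence
$\|q_N\|_{\ell^1}\to0$ uniformly on compact subsets of $L^2_0$.
\end{Lemma}

\begin{proof}
(a) If $c\neq0$ and $c_1=0$, then $|p_c|\ge\sigma>1/4$. If $c_1\ne0$,
the bound on $\re p_c$ determines $c_1$. The bound on $\im p_c$ then
determines $c_2$, because $\sigma>1/2$.

(b) By (\ref{reim}), the sum over $c_2$ is at most
$$
C\big(1+|c_1||c_1+2\im k|\big)^{-3/4}
\le C(1+c_1^2)^{-3/4}+C\big(1+(c_1+2\im k)^2\big)^{-3/4}.
$$
The sum of the right side over $c_1$ is bounded uniformly in $k$.

(c) Suppose that $|p_c(k)|,|p_{c+m}(k)|\le M$. Since $m_1\ne0$ and
$$
p_{c+m}-p_c=m_1^2+i\sigma m_2+2m_1(c_1-ik),
$$
both $\re k$ and $c_1+\im k$ are bounded in terms of $M$ and $m$. So is
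$\im k$, because $\re p_c=(c_1+\im k)^2-(\im k)^2$. Thus
$a_ca_{c+m}>M$ for all $c$ once $|k|$ is large, which proves the first
claim. The second follows by dominated convergence and Dini's theorem.
\end{proof}

Let $\cW$ be the Wiener algebra, with norm
$\|\phi\|_\cW=\sum|\hat\phi(c)|$. We write $p$ and $a$ for the Fourier
multipliers with symbols $p_c(k)$ and $a_c(k)$. The domain of
$L_k=p-u$ is $\cD=\{\phi\in L^2:a\phi\in L^2\}$, which does not depend
on $k$. By Lemma \ref{symbol}(b), $\cD\subset\cW$. In particular,
elements of $\cD$ are continuous, and multiplication by $u$ maps $\cD$
into $L^2$. For fixed $k$,
$$
\|u(p-\lambda)^{-1}\|\le\|u\|\Big(\sum_c|p_c-\lambda|^{-2}\Big)^{1/2}
\to0\quad\text{as }\lambda\to-\infty .
$$
Therefore $L_k$ is closed and has compact resolvent.

\begin{Lemma}\label{weak}
Let $u_n\to u$ weakly in $L^2_0$ and let $k\in\mathbb C$. Then
$\lambda\in Sp(L_k(u))$ if and only if $\lambda=\lim\lambda_n$ with
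$\lambda_n\in Sp(L_k(u_n))$ for all large $n$.
\end{Lemma}

\begin{proof}
Fix $\lambda_0$ different from all $p_c(k)$, and for $w\in L^2$ put
$K(w)=a^{7/8}(p-\lambda_0)^{-1}w\,a^{-7/8}$. Its Hilbert--Schmidt norm
satisfies
$$
\|K(w)\|_{HS}^2\le C\sum_m|\hat w(m)|^2\sum_ca_{c+m}^{-1/4}a_c^{-7/4}.
$$
The inner sum is at most $A$ and tends to zero as $|m|\to\infty$. Hence
$\|K(u_n)-K(u)\|_{HS}\to0$.

Since $a^{-7/8}$ maps $L^2$ into $\cW$, the substitution
$\phi=a^{-7/8}f$ shows that $\lambda\in Sp(L_k(u))$ exactly when
$I-K(u+\lambda-\lambda_0)$ has a nontrivial kernel. So the spectrum is
the zero set of the entire function
$\det_2(I-K(u+\lambda-\lambda_0))$, which is not identically zero. The
regularized determinant is Lipschitz on bounded sets of
Hilbert--Schmidt operators \cite[Chapter 9]{Si}. Thus the entire
functions associated with $u_n$ converge locally uniformly to the one
associated with $u$, and Hurwitz's theorem applies.
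\end{proof}

\begin{Proposition}\label{cons}
If $u(t)$ is the solution of (\ref{KP}) with real data $u_0\in L^2_0$,
then $\cC(u(t))=\cC(u_0)$ for all $t$.
\end{Proposition}

\begin{proof}
By Bourgain's theorem and Lemma \ref{weak}, it suffices to treat smooth
solutions. For these the fact is classical, and we recall a proof.
Equation (\ref{KP}) is equivalent to $\partial_tL=[M,L]$, where
$$
M=-4\partial_x^3-6u\partial_x-3u_x-3\sigma(\partial_x^{-1}u_y).
$$
Hence $\partial_tL_k=[M_k,L_k]$ with $M_k=e^{-kx}Me^{kx}$.

Take a circle that avoids the spectrum of $L_k$ at time $t_0$. For $t$
near $t_0$, let $P$ be the corresponding Riesz projection, and let $Z$
be the restriction of $L_k$ to its finite-dimensional range. The range
consists of smooth functions, since $(p-\lambda_0)^{-1}$ gains one
derivative. So for $n\ge1$,
$$
\frac{d}{dt}\operatorname{tr}Z^n
=n\operatorname{tr}\big(Z^{n-1}P(\partial_tL_k)P\big)
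=n\operatorname{tr}\big(Z^{n-1}[PM_kP,Z]\big)=0 .
$$
The eigenvalues inside the circle are therefore constant near $t_0$. It
follows that, for each $\lambda$, the set of $t$ with
$\lambda\in Sp(L_k(u(t)))$ is both open and closed.
\end{proof}

\begin{Lemma}\label{series}
Let $f$ be a power series with $f(0)=0$ and radius of convergence
greater than $2r$. Consider sequences $g$ with $\|g\|_{\ell^1}\le r$.

(a) If $\omega$ is subexponential and $g\in\ell^1(\omega^2)$, then
$f(g)\in\ell^1(\omega^2)$, and $g\mapsto f(g)$ is continuous in the
norm of this space.

(b) If $\omega(m)=(1+|m|)^s$, $s\ge0$, then
$\|f(g)\|_{\ell^1(\omega^2)}\le C(s,f,r)\|g\|_{\ell^1(\omega^2)}$.

(c) If $g$ decays exponentially, so does $f(g)$.
\end{Lemma}

\begin{proof}
(a) This is the Gelfand--Raikov--Shilov argument. A character of the
convolution algebra $\ell^1(\omega^2)$ has the form
$g\mapsto\sum g(m)z_1^{m_1}z_2^{m_2}$, and subexponential growth forces
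$|z_1|=|z_2|=1$. So the spectrum of $g$ lies in $|z|\le r$, and the
claim follows from the holomorphic functional calculus.

(b) We have $\omega(m^1+\dots+m^n)^2\le n^{2s}\sum_i\omega(m^i)^2$.
Hence $\|g^{*n}\|_{\ell^1(\omega^2)}\le
n^{2s+1}r^{n-1}\|g\|_{\ell^1(\omega^2)}$.

(c) For small $\alpha>0$ the norm of $g$ in the algebra
$\ell^1(e^{\alpha|m|})$ is at most $2r$.
\end{proof}

\section{Estimates of the reduced matrix}

In this section $|k|\ge N$ and $q=q_N$. We put
$\e=100(A\|q\|_{\ell^1})^{1/2}$ and assume that $\e\le1/2$. For
$n\ge1$ and $l,l'\in\Z^2$, let
$$
\Pi_n(l,l')=\sum_{c^1,\dots,c^{n-1}\in\Z^2}\
\prod_{i=1}^n|\hat u(c^i-c^{i-1})|\prod_{i=1}^{n-1}a_{c^i}^{-1},
\qquad c^0=l,\quad c^n=l' .
$$

\begin{Lemma}\label{path}
$\Pi_n(l,l')^2\le A^{n-1}(a_la_{l'})^{1/8}\,q^{*n}(l'-l)$.
\end{Lemma}

\begin{proof}
Write $a^{-1}=a^{-7/8}a^{-1/8}$. By Cauchy's inequality and Lemma
\ref{symbol}(b),
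$$
\Pi_n(l,l')^2\le A^{n-1}\sum_{c^1,\dots,c^{n-1}}\
\prod_{i=1}^n|\hat u(c^i-c^{i-1})|^2\prod_{i=1}^{n-1}a_{c^i}^{-1/4}.
$$
The last product equals
$(a_la_{l'})^{1/8}\prod_{i=1}^n(a_{c^{i-1}}a_{c^i})^{-1/8}$. It remains
to use (\ref{rho}).
\end{proof}

Let $S$ be $\{0\}$ or $\{0,b\}$, and suppose that
\be\label{sep}
a_l\le2\ \text{ for } l\in S,\qquad
|p_c(k)-\lambda|\ge a_c/100\ \text{ for } c\notin S .
\ee
Denote by $R$ the multiplier with symbol $(p_c-\lambda)^{-1}$ for
$c\notin S$ and $0$ for $c\in S$.

\begin{Proposition}\label{red}
Under these assumptions $I-Ru$ is invertible on $\cW$. For $l,l'\in S$
put
$$
\phi_l=(I-Ru)^{-1}e_l,\qquad G=(I-Ru)^{-1}R,\qquad
B_{l'l}=\widehat{u\phi_l}(l').
$$
Then, with $C_0=2\cdot10^4A$,
\be\label{est1}
\|\phi_l-e_l\|_\cW\le3\e,\qquad \|Gf\|_\cW\le C\|f\|,\qquad
|B_{l'l}|\le2\e,
\ee
\be\label{est2}
|B_{l'l}-\hat u(l'-l)|^2\le E(q)(l'-l).
\ee
The functions $\phi_l$ and $B_{l'l}$ are analytic in $(k,\lambda)$ on
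open sets where the assumptions hold. For $f\in L^2$, the solutions
$\phi\in\cD$ of $(L_k-\lambda)\phi=f$ are the functions
$\phi=\sum_{l\in S}x_l\phi_l+Gf$ for which
\be\label{system}
(p_{l'}-\lambda)x_{l'}-\sum_{l\in S}B_{l'l}x_l=\widehat{(f+uGf)}(l'),
\qquad l'\in S,
\ee
and then $x_l=\hat\phi(l)$.
\end{Proposition}

\begin{proof}
Let $c\in\Z^2$ and $n\ge1$. The coefficient of $(Ru)^ne_c$ with index
$c'$ is at most $100^na_{c'}^{-1}\Pi_n(c,c')$ in modulus. By Lemma
\ref{path} and Cauchy's inequality,
\be\label{power}
\|(Ru)^ne_c\|_\cW\le100^nA^{\frac{n-1}2}a_c^{1/16}
\sum_{c'}a_{c'}^{-15/16}\,q^{*n}(c'-c)^{1/2}\le a_c^{1/16}\e^n .
\ee
Also $\sum_ca_c^{1/16}|\widehat{Rf}(c)|\le100\sqrt A\,\|f\|$. Hence
$$
\|(Ru)^nRf\|_\cW\le100\sqrt A\,\e^n\|f\|,\qquad n\ge0 .
$$
Since $\|u\phi\|\le\|u\|\,\|\phi\|_\cW$, the series $\sum(Ru)^n$
converges in the operator norm of $\cW$. This proves invertibility and,
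together with (\ref{power}), the first two bounds in (\ref{est1}).

Next, $B_{l'l}=\sum_{n\ge1}B^{(n)}$, where
\be\label{Bn}
B^{(n)}=\sum_{c^1,\dots,c^{n-1}\notin S}
\frac{\hat u(l'-c^{n-1})\cdots\hat u(c^2-c^1)\,\hat u(c^1-l)}
{(p_{c^{n-1}}-\lambda)\cdots(p_{c^1}-\lambda)}
\ee
and $B^{(1)}=\hat u(l'-l)$. Lemma \ref{path} gives
$$
|B^{(n)}|^2\le(10^4A)^nq^{*n}(l'-l)\le\e^{2n}.
$$
This yields the third bound in (\ref{est1}). It also yields
(\ref{est2}), because
$|\sum_{n\ge2}B^{(n)}|^2\le\sum_{n\ge2}2^n|B^{(n)}|^2$. Analyticity
follows from the uniform convergence of the series.

Finally, put $x_l=\hat\phi(l)$. The Fourier components of
$(p-\lambda)\phi=u\phi+f$ outside $S$ say that
$(I-Ru)\phi=\sum x_le_l+Rf$. For any given numbers $x_l$ this equation
has a unique solution in $\cW$. That solution lies in $\cD$ and has
coefficients $x_l$ on $S$. The components in $S$ are (\ref{system}).
\end{proof}

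\section{Proof of Theorem \ref{T3}}

We take $\eta_0$, and hence $\e$, sufficiently small. All implied
constants in this section are absolute. Fix a high $b$, and use the
coordinates $\lambda$ and $\mu=\lambda-\zeta$, where $\zeta=p_b(k)$.

In the bidisc $|\lambda|,|\mu|<1/8$ we have $|\zeta|<1/4$ and
$|k|\ge N$. By Lemma \ref{symbol}(a), condition (\ref{sep}) holds there
with $S=\{0,b\}$. Put
$$
X=\lambda+B_{00},\quad Y=\mu+B_{bb},\quad \beta^+=B_{b0},\quad
\beta^-=B_{0b},\quad \theta=\frac{\phi_0(0,0)}{\phi_b(0,0)} .
$$
By (\ref{system}), the eigenfunctions are the nonzero functions
$x_0\phi_0+x_b\phi_b$ with
\be\label{matrix}
\begin{pmatrix}X&\beta^-\\ \beta^+&Y\end{pmatrix}
\begin{pmatrix}x_0\\x_b\end{pmatrix}=0 .
\ee
So the spectral curve is given by $F:=XY-\beta^+\beta^-=0$.

The functions $B_{l'l}$ and $\theta-1$ are $O(\e)$. By Cauchy's
estimates, so are their first derivatives in the closed bidisc $U$ of
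radius $1/10$. The contraction principle shows that $X=Y=0$ has a
unique solution $(\lambda_*,\mu_*)$ in $U$, and it is $O(\e)$. We define
$$
\beta_b^\pm=\beta^\pm(\lambda_*,\mu_*),\qquad
\tau=|\beta_b^+|+|\beta_b^-|=O(\e),\qquad \zeta_*=\lambda_*-\mu_* .
$$
Then (\ref{err}) is a special case of (\ref{est2}). Write
$\lambda'=\lambda-\lambda_*$, $\mu'=\mu-\mu_*$,
$\zeta'=\zeta-\zeta_*$ and $h=|\lambda'|+|\mu'|$. In $U$ we have
\be\label{lin}
X=\lambda'+O(\e h),\qquad Y=\mu'+O(\e h),\qquad
\beta^\pm=\beta_b^\pm+O(\e h).
\ee

\begin{Lemma}\label{branch}
For $|\zeta|\le1/32$, the function $F$ has exactly two zeros
$\lambda_1,\lambda_2$ in $|\lambda|<1/15$, counted with multiplicity.
Each lies within $O(\sqrt\e)$ of $0$ or of $\zeta$. The analytic
function $d_b=(\lambda_1-\lambda_2)^2$ equals $\zeta^2+O(\e)$ and has
exactly two zeros. With a suitable choice of the square root, they
satisfy
\be\label{zpm}
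\zeta_b^\pm-\zeta_*=\pm2\sqrt{-\beta_b^+\beta_b^-}+O(\sqrt\e\,\tau).
\ee
\end{Lemma}

\begin{proof}
The points in question lie in the interior of $U$, where
$F=\lambda(\lambda-\zeta)+O(\e)$. So the first two claims follow from
Rouch\'e's theorem. Symmetric polynomials in $\lambda_1,\lambda_2$ are
analytic in $\zeta$.

Let $F_0=\lambda'(\lambda'-\zeta')-\beta_b^+\beta_b^-$ and
$\ell=|\zeta'|+\tau$, and suppose that $\ell>0$. The circle
$|\lambda'|=2\ell$ lies in $|\lambda|<1/15$. On it $|F_0|\ge\ell^2$,
while $F-F_0=O(\e\ell^2)$ by (\ref{lin}). Thus it encloses the two
zeros of $F$ and the two zeros of $F_0$. In the variable $\lambda'$,
the sums of the $n$th powers of these zeros differ by
$$
-\frac{n}{2\pi i}\oint(\lambda')^{n-1}\log\frac{F}{F_0}\,d\lambda'
=O(\e\ell^n),\qquad n=1,2 .
$$
Hence
\be\label{disc}
d_b=(\zeta')^2+4\beta_b^+\beta_b^-+O\big(\e(|\zeta'|+\tau)^2\big),
\ee
and by continuity this holds for $\ell=0$ as well. In particular
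$d_b=\zeta^2+O(\e)$, so $d_b$ has exactly two zeros.

If $\tau=0$, then (\ref{disc}) shows that both zeros equal $\zeta_*$.
If $\tau>0$, apply Rouch\'e's theorem to (\ref{disc}) on the union of
the discs of radius $C\sqrt\e\,\tau$ about the points
$\zeta'=\pm2\sqrt{-\beta_b^+\beta_b^-}$, with $C$ large. This gives
(\ref{zpm}).
\end{proof}

The third vertex is found as in \cite{Ba}, by imposing one linear
condition on a two-dimensional space.

\begin{Lemma}\label{third}
There is exactly one point of $U$ at which an eigenfunction vanishes at
$x=y=0$. This point is $O(\e)$, and its coordinate $\zeta=\nu_b$
satisfies
\be\label{nu}
\nu_b-\zeta_*=\beta_b^--\beta_b^++O(\e\tau).
\ee
\end{Lemma}

\begin{proof}
The elements of the span of $\phi_0,\phi_b$ that vanish at the origin
are the multiples of $\phi_0-\theta\phi_b$. By (\ref{matrix}), this
function is an eigenfunction exactly when $X=\theta\beta^-$ and
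$Y=\beta^+/\theta$. These equations say that $(\lambda,\mu)$ is a fixed
point of the map $(\theta\beta^--B_{00},\ \beta^+/\theta-B_{bb})$. This
map is a contraction of $U$ with values $O(\e)$. At its fixed point,
(\ref{lin}) gives
$$
\lambda'=\beta_b^-+O(\e(h+\tau)),\qquad
\mu'=\beta_b^++O(\e(h+\tau)).
$$
So $h\le2\tau$, and (\ref{nu}) follows.
\end{proof}

Write $\beta_b^-=P^2$ and $\beta_b^+=-Q^2$. Up to a translation and
errors $O(\sqrt\e\,\tau)$, the vertices $\zeta_b^\pm$ and $\nu_b$ are
$\pm2PQ$ and $P^2+Q^2$. Since $|P-Q|^2+|P+Q|^2=2\tau$, we obtain
$$
|\nu_b-\zeta_b^+|+|\nu_b-\zeta_b^-|=\big(2+O(\sqrt\e)\big)\tau .
$$
The left side is at most $2(|\gamma_b|+|\delta_b|)$, and it is at least
as large as each of $|\gamma_b|$ and $|\delta_b|$. This proves
(\ref{two}). It remains to consider real potentials.

\begin{Lemma}\label{real}
If $u$ is real, then $\beta_b^-=\overline{\beta_b^+}$ and
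$d_b(-\bar\zeta)=\overline{d_b(\zeta)}$.
\end{Lemma}

\begin{proof}
We have
$$
p_c(k)-\lambda=c_1(c_1-b_1)+i\sigma\Big(c_2-\frac{c_1b_2}{b_1}\Big)
-\Big(1-\frac{c_1}{b_1}\Big)\lambda-\frac{c_1}{b_1}\,\mu .
$$
This expression goes over into its complex conjugate if $c$ is replaced
by $b-c$ and $(\lambda,\mu)$ by
$\iota(\lambda,\mu)=(\bar\mu,\bar\lambda)$. Since
$\hat u(-m)=\overline{\hat u(m)}$, formula (\ref{Bn}) gives
$B_{b-l',b-l}\circ\iota=\overline{B_{l'l}}$. Hence
$$
X\circ\iota=\overline Y,\qquad Y\circ\iota=\overline X,\qquad
\beta^\mp\circ\iota=\overline{\beta^\pm},\qquad
F\circ\iota=\overline F .
$$
By uniqueness, $\iota$ fixes $(\lambda_*,\mu_*)$, which proves the
first claim. Also, the two zeros of $F$ above $-\bar\zeta$ are
$\overline{\lambda_1-\zeta}$ and $\overline{\lambda_2-\zeta}$, which
proves the second.
\end{proof}

For real $u$, (\ref{zpm}) now gives
$|\gamma_b|=(2+O(\sqrt\e))\tau\ge\tau$. Theorem \ref{T3} is proved.

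The deviations cannot be deleted for complex potentials. If
$\hat u(m)=0$ whenever $m_1<0$, then (\ref{Bn}) shows that
$F=\lambda\mu$. So $\gamma_b=0$ for all high $b$, however rough $u$ is.

\section{Proof of Theorem \ref{T4}}

We express $\|u\|^2$ as a limit of contour integrals over the spectral
curve. Let $u\in L^2_0$ be real, and let $N$ be so large that
$\|q_{N-1}\|_{\ell^1}\le\eta_0$. We apply Sections 3 and 4 with $N-1$
in place of $N$, so that $b$ is high when $|k_b|\ge N$.

Consider the open set where $|k|>N-1$ and $|p_c(k)|>1/40$ for all
$c\ne0$. On this set (\ref{sep}) holds with $S=\{0\}$ for
$|\lambda|\le1/80$. By Proposition \ref{red} and Rouch\'e's theorem,
$L_k$ has exactly one eigenvalue $\lambda(k)$ in $|\lambda|<1/80$,
namely the root of
\be\label{single}
\lambda+B_{00}(k,\lambda)=0 .
\ee
It is analytic in $k$ and is $O(\e)$. In (\ref{single}), $B_{00}$ is
formed with $S=\{0\}$.

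Let $D_b=\{k:|p_b(k)|<1/32\}$, and let $\Omega_N$ be the union of the
disc $|k|<N$ and all the discs $D_b$ that meet it. By Lemma
\ref{symbol}(a), the discs concentric with the $D_b$ and eight times
larger are disjoint. If $D_b$ meets the circle $|k|=N$, the larger disc
contains an arc of that circle longer than the radius of $D_b$. So
$\partial\Omega_N$ has length $O(N)$. It also avoids every $D_b$, and
we may define
$$
I_N(u)=-\frac2\pi\,\im\oint_{\partial\Omega_N}k\,\lambda(k)\,dk .
$$
This number depends only on $N$ and the set $\cC(u)$.

\begin{Lemma}\label{poly}
If $u$ is a real trigonometric polynomial, then $I_N(u)\to\|u\|^2$ as
$N\to\infty$.
\end{Lemma}

\begin{proof}
We use the first terms of the formal Bloch solution (cf.\ \cite{Kr}).
Let $\langle\cdot\rangle$ denote the mean over $\mathbb T^2$. We look
for trigonometric polynomials $\xi_1,\xi_2,\xi_3$ such that
\be\label{formal}
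2\partial_x\xi_1=-u,\qquad 2\partial_x\xi_2=L\xi_1,\qquad
2\partial_x\xi_3=L\xi_2+\tfrac14\|u\|^2 .
\ee
Choose $\xi_1$ with zero mean in $x$. Then $L\xi_1$ has zero mean in
$x$, because $-u\xi_1=\partial_x(\xi_1^2)$. So $\xi_2$ exists, and we
may add to it any trigonometric polynomial $\varkappa(y)$. For every
such choice,
$$
\langle L\xi_2\rangle=-\langle u\xi_2\rangle
=-\langle\xi_1\cdot2\partial_x\xi_2\rangle
=-\langle\xi_1L\xi_1\rangle
=-\langle(\partial_x\xi_1)^2\rangle=-\tfrac14\|u\|^2 .
$$
Adding $\varkappa$ changes the mean of $L\xi_2$ in $x$ by
$\sigma\varkappa'(y)$. We can therefore make the right side of the last
equation in (\ref{formal}) have zero mean in $x$, and $\xi_3$ exists.

Put $\chi=1+\xi_1/k+\xi_2/k^2+\xi_3/k^3$ and
$\lambda_0=-\|u\|^2/(4k^2)$. By (\ref{formal}),
$\|(L_k-\lambda_0)\chi\|=O(|k|^{-3})$. Also $\hat\chi(0)\to1$ as
$|k|\to\infty$. For large $k$ outside the discs $D_b$, (\ref{system})
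and (\ref{est1}) now give
$$
\lambda_0+B_{00}(k,\lambda_0)=O(|k|^{-3}).
$$
Since $\partial_\lambda B_{00}=O(\e)$ for $|\lambda|\le1/160$,
comparison with (\ref{single}) shows that
$\lambda(k)=\lambda_0+O(|k|^{-3})$. Integrating over
$\partial\Omega_N$, we get $I_N(u)=\|u\|^2+O(1/N)$.
\end{proof}

\begin{Lemma}\label{handle}
If $u$ is real and $|k_b|\ge N$, then
$$
\Big|\im\oint_{\partial D_b}k\,\lambda(k)\,dk\Big|\le C|\gamma_b|^2,
$$
where $C$ is an absolute constant.
\end{Lemma}

\begin{proof}
On $\partial D_b$, that is, for $|\zeta|=1/32$, Lemma \ref{branch}
shows that
$$
\lambda(k)=\tfrac12(\lambda_1+\lambda_2)-\tfrac12\sqrt{d_b},
$$
where we take the branch of $\sqrt{d_b}$ that is close to $\zeta$. The
first term is analytic in $D_b$. Since $k=k_b+i\zeta/(2b_1)$, we obtain
\be\label{J}
\oint_{\partial D_b}k\,\lambda(k)\,dk
=-\frac{ik_b}{4b_1}J_0+\frac{J_1}{8b_1^2},\qquad
J_n=\oint\zeta^n\sqrt{d_b}\,d\zeta .
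\ee

The function $d_b/((\zeta-\zeta_b^+)(\zeta-\zeta_b^-))$ is analytic in
the disc and close to $1$ on its boundary. So it is close to $1$
throughout the disc, and it has a bounded analytic square root.
Contracting the contour to the segment $[\zeta_b^-,\zeta_b^+]$ gives
$|J_0|+|J_1|\le C|\gamma_b|^2$.

The factor $k_b/b_1$ in (\ref{J}) is unbounded, but its imaginary part
equals $-1/2$. By Lemma \ref{real},
$\sqrt{d_b}(-\bar\zeta)=-\overline{\sqrt{d_b}(\zeta)}$. Hence the
Laurent coefficient of $\zeta^{-1}$ in $\sqrt{d_b}$ is real, and so is
$iJ_0$. The imaginary part of the first term on the right of (\ref{J})
therefore has modulus $|J_0|/8$.
\end{proof}

\begin{Proposition}\label{trace}
For every real $u\in L^2_0$ and all large $N$,
\be\label{final}
\big|I_N(u)-\|u\|^2\big|\le C\|q_{N-1}\|_{\ell^1},
\ee
where $C$ is an absolute constant.
\end{Proposition}

\begin{proof}
Let $N'\ge N+1$. By Cauchy's theorem, the integrals of $k\lambda(k)$
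over $\partial\Omega_{N'}$ and $\partial\Omega_N$ differ by the sum of
the integrals over those $\partial D_b$ for which
$D_b\subset\Omega_{N'}\setminus\Omega_N$. All these $b$ satisfy
$|k_b|\ge N$. By Lemma \ref{handle} and by (\ref{up}), which uses only
Theorem \ref{T3},
$$
|I_{N'}(u)-I_N(u)|\le C\sum_{|k_b|\ge N}|\gamma_b|^2
\le C\|q_{N-1}\|_{\ell^1}.
$$
For a trigonometric polynomial, we let $N'\to\infty$ and obtain
(\ref{final}) from Lemma \ref{poly}.

In general, let $u_n=\sum_{|m|\le n}\hat u(m)e_m$. The sequence
$q_{N-1}$ of $u_n$ is dominated by that of $u$. So the same $N$ is
admissible for every $u_n$, and $|I_N(u_n)-\|u_n\|^2|$ is at most the
right side of (\ref{final}). By Lemma \ref{weak}, the eigenvalue
$\lambda(k)$ of $L_k(u_n)$ converges to that of $L_k(u)$ at each point
of $\partial\Omega_N$. These eigenvalues are bounded by $1/80$, so
$I_N(u_n)\to I_N(u)$. This proves (\ref{final}).
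\end{proof}

By Proposition \ref{trace} and Lemma \ref{symbol}(c),
$\|u\|^2=\lim_{N\to\infty}I_N(u)$. The right side is determined by
$\cC(u)$, which proves Theorem \ref{T4}.

\end{document}
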